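\documentclass[a4paper,12pt]{article}
\usepackage{amsthm,amssymb,amsmath,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{fact}[equation]{Fact}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathcal U}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\bb}{\hat\beta}

\title{\textbf{Mode Locking for Dissipative Twist Maps\\ with Negative Schwarzian Derivative}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study dissipative twist maps of the annulus depending on a drift parameter. Under a condition on the Schwarzian derivative, and with no smallness assumption on the Jacobian, we show that the endpoints of the irrational Arnold tongues form a set of Hausdorff dimension at most $1/2$. Hence the upper and lower rotation numbers of the Birkhoff attractor are rational for almost every drift. The result applies to the dissipative standard map with any Jacobian $0<b<1$ and any amplitude $K\geq 1+b$.
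\end{abstract}

\section{Introduction}
\subsection{Motivation}
This paper concerns the families of diffeomorphisms of the annulus $\R/\Z\times\R$ given by
\begin{equation}\label{family}
F_t(x,y)=(x+y',y'),\qquad y'=by+\varphi(x)+t .
\end{equation}
They twist the vertical direction and multiply area by $b\in(0,1)$. The choice $\varphi(x)=\frac{K}{2\pi}\sin 2\pi x$ gives the dissipative standard map, which reduces to Arnold's circle map when $b=0$.

For circle maps the dependence on $t$ is well understood. When $K>1$ there is an interval of rotation numbers, and its endpoints are the rotation numbers of two monotone maps with a flat interval \cite{Boyland}. \'Swi\k atek proved that these endpoints are rational for almost every $t$ \cite{Sw2}. Related results are known for expanding maps with flat intervals \cite{Boyd,Veerman,LO} and for critical circle maps \cite{Sw1,GS}.

When $b>0$ the role of the circle is played by the Birkhoff attractor, which has an upper and a lower rotation number \cite{Birkhoff,Charpentier,LC}. Mode locking in this setting has been studied numerically since the eighties \cite{BBJ,WBJ}. Crovisier constructed Arnold tongues for such maps and estimated the size of the rotation set \cite{Crovisier}, and the breakdown of invariant graphs is the subject of \cite{Bohr,ZZ}. To our knowledge, however, the analogue of \'Swi\k atek's theorem has remained open for the dissipative standard map, for every $b>0$. We prove it here in an explicit range of amplitudes, for all $b\in(0,1)$, together with a bound on the Hausdorff dimension.

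\subsection{Assumptions and Notations}
\paragraph{Hypotheses.} Put $g(x)=(1+b)x+\varphi(x)$ and $M=\max g'$.
\begin{enumerate}
\item $0<b<1$, and $\varphi$ is $1$-periodic and of class $C^3$.
\item There are $\alpha<\beta<\alpha+1$ such that on $\Lambda=[\alpha,\beta]$ we have $g'>0$ and
$$Sg=\frac{g'''}{g'}-\frac32\Big(\frac{g''}{g'}\Big)^2\le 0 .$$
\item $g'<b/M$ on $(\beta-1,\alpha)$.
\end{enumerate}
We write $\bb=\beta-1$ and $\gamma=\alpha-\bb>0$. The intervals $\Lambda_m=\Lambda+m$, $m\in\Z$, are called \emph{laps}.

\paragraph{Basic Notations.} We work in the universal cover. In the coordinates $(a,x)=(x-y,x)$ the map is
$$F_t(a,x)=(x,\,g(x)+t-ba).$$
So orbits correspond to solutions of
\begin{equation}\label{rec}
x_{n+1}+bx_{n-1}=g(x_n)+t .
\end{equation}
A sequence is a \emph{$t$-subsolution at $n$} if \eqref{rec} holds with $\le$, and a \emph{$t$-supersolution at $n$} if it holds with $\ge$. Sequences are compared term by term.

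\paragraph{Rotation Number.} An orbit has rotation number $\omega$ if $x_n/n\to\omega$ as $n\to+\infty$. The \emph{tongue} $T(\omega)$ is the set of $t$ for which $F_t$ has such an orbit.

\paragraph{Combinatorics.} A \emph{Farey interval} is an interval $I=(p^-/q^-,p^+/q^+)$ with $p^+q^--p^-q^+=1$ and $q^\pm\geq1$. Its \emph{order} is $\ell(I)=\min(q^-,q^+)$. We always write $p=p^-+p^+$ and $q=q^-+q^+$. The mediant $p/q$ cuts $I$ into two Farey intervals, $I_L$ on the left and $I_R$ on the right. Each irrational number lies in a nested sequence of Farey intervals whose orders tend to infinity. No fraction in $I$ has denominator less than $q$, so
\begin{equation}\label{itin}
\lfloor n\omega\rfloor=\lfloor n\omega'\rfloor\qquad\text{for irrational }\omega,\omega'\in I\text{ and }|n|<q .
\end{equation}

\subsection{Discussion and Statement of the Results}

\begin{theorem}\label{main}
Let $F_t$ satisfy the hypotheses above.
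\begin{enumerate}
\item For every irrational $\omega$ the tongue $T(\omega)$ has a minimum, a maximum and a non-empty interior.
\item The set $E=\{\min T(\omega),\ \max T(\omega):\omega\notin\mathbb Q\}$ has Hausdorff dimension at most $1/2$.
\end{enumerate}
\end{theorem}

The first claim is the counterpart of a theorem of Boyland \cite{Boyland} and is close to the subject of \cite{Crovisier}. We need it as a step towards the second claim, which is the main result.

Let $\rho^\pm(t)$ be the upper and lower rotation numbers of the Birkhoff attractor of $F_t$. Let $\rho_{\max}(t)$ and $\rho_{\min}(t)$ be the extreme rotation numbers in the global attractor. The definitions are recalled in Section \ref{secB}.

\begin{theorem}\label{birk}
Let $F_t$ satisfy the hypotheses above.
\begin{enumerate}
\item For $t\notin E$ the numbers $\rho^\pm(t)$, $\rho_{\max}(t)$, $\rho_{\min}(t)$ are all rational.
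\item For $t$ outside the union of $E$ with a countable set, these four numbers do not change when $\varphi+t$ is replaced by any $1$-periodic $C^1$ function which is uniformly close enough to it.
\item If $\rho^+(t)$ or $\rho^-(t)$ is irrational, then $\rho^+(t)\neq\rho^-(t)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{std}
Theorems \ref{main} and \ref{birk} hold for the dissipative standard map whenever $0<b<1$ and $K\ge1+b$. More generally, they hold if $K>0$ and
\begin{equation}\label{range}
(1+b+K)\Big(2(1+b)-\sqrt{(1+b)^2+3K^2}\Big)<b .
\end{equation}
\end{corollary}

Some hypothesis is needed, since for small $K$ smooth invariant circles with irrational rotation number occur for a set of $t$ of positive measure. Our method does not reach all the way down to the breakdown of these circles, and we do not claim that $1/2$ is sharp. In the area-preserving case, Shi and Xue recently proved the completeness of Aubry's staircase assuming uniform hyperbolicity \cite{SX}. We make no hyperbolicity assumption, and no genericity assumption.

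The top of the attractor is described by a circle map with a flat interval. The difficulty is that this map is only Lipschitz and depends on $t$ in an uncontrolled way, so one-dimensional distortion estimates do not apply to it. We work instead with \eqref{rec}. The main observation is that the condition $Sg\le0$ makes the set of subsolutions convex in suitable projective coordinates, jointly with the parameter $t$. This gives a recursive inequality for the sizes of parameter windows, valid for all partial quotients.

Several ingredients are classical. Sub- and supersolutions for twist maps are used as in Angenent \cite{Angenent}. The use of the Schwarzian derivative for invariant curves of twist maps goes back to Herman \cite{Herman}, and the third hypothesis is a converse KAM condition of the type found by Mather and Bohr \cite{Mather,Bohr}. Comparing a flat interval with the neighbouring gaps by cross-ratios is the basic idea of \cite{Sw1,Sw2,GJSTV}. The Appendix adapts the smallest interval argument for maps with negative Schwarzian derivative \cite{Guck}, and the exponent $1/2$ arises as in Good's theorem on continued fractions \cite{Good}.

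\paragraph{Standing assumption.} The reflection $(x,y)\mapsto(-x,-y)$ replaces $\varphi(x)$ by $-\varphi(-x)$ and $t$ by $-t$, and it preserves the hypotheses. So we only treat $\min T(\omega)$, $\rho^+$ and $\rho_{\max}$.

\section{Technical Tools}
\subsection{Comparison of Sequences}

\begin{fact}\label{comp}
Fix $t$.
\begin{enumerate}
\item Let $r\le x$, where $r$ is a supersolution and $x$ a subsolution at $n$. If $r_n=x_n$, then $r_{n\pm1}=x_{n\pm1}$.
\item The maximum of two supersolutions is a supersolution.
\item Let $r\le x$ be a supersolution and a subsolution on an interval $J\subset\Z$, with $r_n,x_n$ in a common lap for each $n\in J$. At the sites adjacent to $J$, if any, prescribe values between those of $r$ and $x$. Then there are a least and a greatest solution on $J$ which lie between $r$ and $x$ and take these boundary values.
\end{enumerate}
\end{fact}
The first two claims are immediate. For the third, replace each $y_n$, $n\in J$, by the point $\zeta$ of its lap with $g(\zeta)+t=y_{n+1}+by_{n-1}$. This operation preserves order. Its iterates increase if we start from $r$, and decrease if we start from $x$.

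\subsection{Distortion Techniques}
For $A,B>0$ and $0\le\lambda\le1$ let
$$\langle A,B\rangle_\lambda=\Big(\frac{1-\lambda}{A}+\frac{\lambda}{B}\Big)^{-1}.$$
For $0<\lambda<1$ we extend it by continuity to $A,B\geq0$. As a function of $(A,B)$ it is increasing, concave and homogeneous, hence superadditive. If $0<A\le B$, then
\begin{equation}\label{der}
\frac AB(B-A)\le\frac{\partial}{\partial\lambda}\langle A,B\rangle_\lambda\le\frac BA(B-A).
\end{equation}
Given sequences $x,x'\ge r$, their \emph{interpolation over $r$} is
$$Z_n(\lambda)=r_n+\langle x_n-r_n,\,x'_n-r_n\rangle_\lambda .$$

\begin{lemma}\label{interp}
Let $t,t'\le t^*$ and $x,x'\geq r$. Suppose that at the site $n$ the sequence $r$ is a $t^*$-supersolution, $x$ is a $t$-subsolution, $x'$ is a $t'$-subsolution, and $r_n,x_n,x_n'$ lie in one lap. Then $Z(\lambda)$ is a $t_\lambda$-subsolution at $n$, where
$$t^*-t_\lambda=\langle t^*-t,\,t^*-t'\rangle_\lambda .$$
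\end{lemma}
\begin{proof}
Let $\Delta(X)=g(r_n+X)-g(r_n)$, for $X\geq0$ such that $r_n+X$ is in the lap. The function $\psi(w)=1/\Delta(1/w)$ is defined on a half-line and is obtained from $g$ by composing with M\"obius maps. Thus $\psi'>0$ and $S\psi\le0$, that is, $(\psi')^{-1/2}$ is convex. This last function has the finite limit $\sqrt{g'(r_n)}$ at $+\infty$, so it is non-increasing. Therefore $\psi$ is convex, which means that
\begin{equation}\label{conv}
\Delta(\langle X,X'\rangle_\lambda)\ge\langle\Delta(X),\Delta(X')\rangle_\lambda .
\end{equation}
Now put $X=x-r$, $X'=x'-r$ and $e=r_{n+1}+br_{n-1}-g(r_n)-t^*\ge0$. The subsolution inequality for $x$ reads
$$\Delta(X_n)\ge X_{n+1}+bX_{n-1}+(t^*-t)+e,$$
and similarly for $x'$. By \eqref{conv} and superadditivity, the same inequality holds for $Z(\lambda)-r$ and $t_\lambda$.
\end{proof}

By reflection, Lemma \ref{interp} has a mirror version, which interpolates two supersolutions lying below a subsolution.

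\subsection{Barriers and Circle Maps with a Flat Interval}\label{secbar}
We use the following standard facts about continuous non-decreasing lifts $f$ of degree one; see \cite{Boyland}. The rotation number $\rot f$ is continuous and monotone in $f$. If $\rot f=\omega$ is irrational, then $\rot(f-\delta)<\omega<\rot(f+\delta)$ for $\delta>0$, and there is a continuous non-decreasing lift $\Theta$ of degree one with $\Theta\circ f=\Theta+\omega$.

Let $\U$ be the set of non-decreasing left-continuous functions $u$ with $u(x+1)=u(x)+1$. For $u\in\U$ and $t\in\R$ define
$$\Phi(x)=g(x)+t-bu(x),\quad f(x)=\max_{x'\le x}\Phi(x'),\quad P_tu(y)=\min\{x:\Phi(x)\ge y\}.$$
The function $\Phi$ is left-continuous and upper semicontinuous, and $\Phi(x')-\Phi(x)\le M(x'-x)$ for $x<x'$. Hence $f$ is a non-decreasing $M$-Lipschitz lift of degree one, $P_tu\in\U$, and $\Phi(P_tu(y))=y$. Also, $P_tu$ increases with $u$ and decreases with $t$.

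We call $u$ a \emph{barrier for $t$} if $P_tu=u$, and we call $\rot f$ its rotation number. For a barrier,
\begin{equation}\label{inv}
u(y)\le x\iff y\le f(x),\qquad\qquad f(u(y))=\Phi(u(y))=y .
\end{equation}

\begin{fact}\label{bar}
Let $u$ be a barrier for $t$.
\begin{enumerate}
\item Backward sequences $x_{-n}=u^n(x_0)$ are $t$-solutions. Forward orbits of $f$ are $t$-supersolutions.
\item If $x$ is a $(t-\delta)$-subsolution at $n$ and $x_n\le f(x_{n-1})$, then $x_{n+1}\le f(x_n)-\delta$.
\item $\Phi$ is strictly decreasing on $[\bb,\alpha]$, and $f$ is constant on $[\bb,\alpha']$ for some $\alpha'>\alpha$.
\end{enumerate}
\end{fact}
\begin{proof}
The first two claims follow from \eqref{inv} and $\Phi\le f$. Since $f$ is $M$-Lipschitz and $f\circ u$ is the identity, $u(x')-u(x)\ge(x'-x)/M$ for $x<x'$. By the third hypothesis, $\Phi$ strictly decreases on $[\bb,\alpha]$. By upper semicontinuity, $\Phi<\Phi(\bb)$ also slightly to the right of $\alpha$.
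\end{proof}

Suppose now that $u$ has irrational rotation number $\omega$. Normalize $\Theta$ so that it vanishes on the flat interval $[\bb,\alpha']$, and write
$$\Theta^{-1}(\theta)=[h(\theta),h^+(\theta)].$$
The function $h$ is strictly increasing and left-continuous, and $h^+$ is its right limit. We have
\begin{equation}\label{laps}
h(\theta)\in\Lambda_{\lceil\theta\rceil-1},\qquad h^+(\theta)\in\Lambda_{\lfloor\theta\rfloor},\qquad h(0)\le\bb<\alpha<h^+(0).
\end{equation}
By \eqref{inv}, $\Theta\circ u=\Theta-\omega$ and $u(h(\theta))=h(\theta-\omega)$. So the sequences $h(\theta+n\omega)$ are $t$-solutions, and so are their limits $h^+(\theta+n\omega)$. We put
$$z_n=h(n\omega),\qquad z_n^+=h^+(n\omega),\qquad V_n=[z_n,z_n^+].$$
Then $f(V_n)\subset V_{n+1}$ and $u(V_n)\subset V_{n-1}$. The intervals $V_n$ are disjoint modulo $1$, so $|V_n|\to0$.

\begin{lemma}\label{tau}
For every irrational $\omega$ there are $t$ and a barrier for $t$ with rotation number $\omega$. Any such $t$ equals $\min T(\omega)$.
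\end{lemma}
\begin{proof}
The set $\mathcal K=\{u\in\U:|u(x)-x+\omega|\le1\text{ for all }x\}$ is convex and compact in $L^1(0,1)$. For $u\in\mathcal K$ let $f_u$ be the map $f$ defined with $t=0$. Convergence in $\mathcal K$ implies convergence at the continuity points of the limit, and hence uniform convergence of the maps $f_u$. So the unique number $t(u)$ with $\rot(f_u+t(u))=\omega$ is continuous in $u$. The function $P_{t(u)}u$ is the left-continuous inverse of $f_u+t(u)$. It belongs to $\mathcal K$ and depends continuously on $u$. Schauder's theorem gives a fixed point, which is the required barrier.

Let $u$ be any barrier for $t$ with rotation number $\omega$. The solution $z$ shows that $t\in T(\omega)$. Let $x$ be a $(t-\delta)$-solution with $\delta>0$. If $x_n\le f(x_{n-1})$ for some $n$, then Fact \ref{bar} gives
$$\limsup x_n/n\le\rot(f-\delta)<\omega .$$
Otherwise, for all $n$,
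$$f(x_n)<x_{n+1}=\Phi(x_n)+b(u(x_n)-x_{n-1})-\delta .$$
Thus $u(x_n)>x_{n-1}+\delta/b$, that is, $x_n>f(x_{n-1}+\delta/b)$. Then $\liminf x_n/n\geq\rot(f+\delta/b)>\omega$. In both cases $x$ does not have rotation number $\omega$.
\end{proof}

From now on $\tau(\omega)=\min T(\omega)$, and for each irrational $\omega$ we fix a barrier for $\tau(\omega)$ with rotation number $\omega$.

\section{Proof of Theorem \ref{main}}
\subsection{Some Technical Lemmas}
The first lemma is where we use $b<1$. It says that a long monotone family of subsolutions ends almost under the barrier.

\begin{lemma}\label{area}
Let $u$ be a barrier for $t$ and $k\ge2$. For $0\le\mu\le1$ let $(Z_n(\mu))_{-k\le n\le0}$ be a $t$-subsolution at all $-k<n<0$, continuous and non-decreasing in $\mu$. Assume that $Z_n(1)-Z_n(0)\le1$ for $n<0$, and that $u(Z_n(1))\le Z_{n-1}(1)$ for $n>-k$. Then for all $\mu$,
$$\big(u(Z_0(0))-Z_{-1}(\mu)\big)\big(Z_0(\mu)-Z_0(0)\big)\le b^{k-1}.$$
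\end{lemma}
\begin{proof}
For $-k<n\le0$ let
$$\Sigma_n=\{(a,Z_n(\mu)):\ 0\le\mu\le1,\ Z_{n-1}(\mu)\le a<u(Z_n(\mu))\}.$$
We claim that $F_t^{-1}(\Sigma_{n+1})\subset\Sigma_n$ for $-k<n<0$. Let $(x,x')=F_t(a,x)\in\Sigma_{n+1}$, with $x'=Z_{n+1}(\lambda)$ and $Z_n(\lambda)\le x<u(x')$. Since $u(x')\le Z_n(1)$, we have $x=Z_n(\mu)$ for some $\mu\ge\lambda$. Then
$$ba=g(x)+t-x'\ge g(Z_n(\mu))+t-Z_{n+1}(\mu)\ge bZ_{n-1}(\mu).$$
Moreover $a<u(x)$, for otherwise $x'\le\Phi(x)$ and $u(x')\le x$. This proves the claim.

The set $\Sigma_{-k+1}$ lies in a unit square, so $\Sigma_0$ has area at most $b^{k-1}$. Finally, $\Sigma_0$ contains the rectangle $[Z_{-1}(\mu),u(Z_0(0)))\times[Z_0(0),Z_0(\mu)]$.
\end{proof}

\paragraph{Standing assumption.} Until the end of Proposition \ref{contr} we fix an irrational $\omega$ and put $t_0=\tau(\omega)$ and $m_n=\lceil n\omega\rceil-1$. Unless stated otherwise, $u,f,\Phi,h,z,z^+,V_n$ refer to the barrier chosen for $\omega$. Constants may depend on $\omega$.

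\medskip
The next statement plays the role of the absence of wandering intervals. It is proved in the Appendix.

\begin{proposition}\label{nowand}
There is no sequence $(x_n)_{n\ge0}$ which is a $t_0$-subsolution at all $n\ge1$ and satisfies $x_0=\alpha$, $x_1\le\Phi(\alpha)$ and $x_n\in V_n$ for all $n\ge1$.
\end{proposition}

We use it to build a supersolution over which we can interpolate with bounded distortion.

\begin{proposition}\label{ref}
There are $t^*>t_0$, $j\geq1$, $c\in(0,1)$ and a $t^*$-supersolution $(r_n)_{n\in\Z}$ with $r_n\in\Lambda_{m_n}$ such that the following hold, with $\bar t=(t_0+t^*)/2$.
\begin{enumerate}
\item Let $y$ be a $t$-solution with $t\le\bar t$ and $y_i\in\Lambda_{m'_i}$ for all $i$. If $m_i'\ge m_i$ for $|i-n|\le j+1$, then $y_n\ge r_n+c$.
\item If $p,q$ are integers and $p-q\omega$ is positive and small enough, then $r_q=r_0+p$.
\end{enumerate}
\end{proposition}
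\begin{proof}
Let $G_m(s)$ be the point of $\Lambda_m$ at which $g$ is closest to $s$. It is continuous in $s$ and non-decreasing in $s$ and $m$. Define
$$R^t_0(\theta)=\alpha+\lfloor\theta\rfloor,\qquad Y_i^t(\theta)=R_i^t(\theta+\omega)+bR_i^t(\theta-\omega)-t,\qquad R^t_{i+1}(\theta)=G_{\lfloor\theta\rfloor}(Y^t_i(\theta)).$$
Each $R_i^t$ is a step function with $R_i^t(\theta+1)=R_i^t(\theta)+1$. It is non-decreasing in $\theta$ and $i$, and continuous in $t$. By induction $R^{t_0}_i\le h^+$, so $Y_i^{t_0}\le g\circ h^+$. Let $R$ and $Y$ be the limits of $R_i^{t_0}$ and $Y_i^{t_0}$. Then $Y\le g\circ R$, that is, each sequence $R(\theta+n\omega)$ is a $t_0$-subsolution.

\emph{First step: $\Theta(R(\theta))=\theta$ for all $\theta$.} By Fact \ref{bar}, the set of $\theta\in\R/\Z$ with $R(\theta)\le f(R(\theta-\omega))$ is forward invariant under the rotation by $\omega$. So it has measure $0$ or $1$. In either case the bounded periodic function $\chi(\theta)=\Theta(R(\theta))-\theta$ is monotone along almost every orbit, and hence almost everywhere constant. Since $R([0,1))\subset\Lambda$ and $\Theta(\Lambda)=[0,1]$, the constant is $0$. As $\Theta\circ R$ is monotone, $\chi=0$ everywhere.

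\emph{Second step: $Y(0)>g(\alpha)$.} Suppose not, and put $x_n=R(n\omega)$. Then $x_0=\alpha$, and $x_n\in V_n$ by the first step. Since $x_0>z_0$, Fact \ref{comp} gives $x_n>z_n$ for all $n$. Let $Z(\mu)$ be the interpolation of $x$ and $z^+$ over $z$. By Lemma \ref{interp} it is a $t_0$-subsolution at all $n<0$. As $z_0^+>\alpha$, we have $Z_0(\mu)>\alpha$ for $\mu>0$. In Lemma \ref{area} let $k\to\infty$ and then $\mu\to0$. We get $u(\alpha)\le x_{-1}$. So $x_1\le g(\alpha)+t_0-bx_{-1}\le\Phi(\alpha)$, contrary to Proposition \ref{nowand}.

\emph{Third step.} By the second step there are $j\geq1$ and $t^*>t_0$ with $Y_j^{t^*}(0)>g(\alpha)$. By monotonicity $Y_j^{t^*}>g(\alpha)$ on $[0,1)$. Hence
$$g\circ R_j^{t^*}\le g\circ R_{j+1}^{t^*}\le Y_j^{t^*}.$$
Let $r_n$ be the left limit of $R_j^{t^*}$ at $n\omega$. Then $r$ is a $t^*$-supersolution with $r_n\in\Lambda_{m_n}$. The second claim holds because $R_j^{t^*}$ is a step function.

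Let $y$ be as in the first claim. We show by induction on $i\le j$ that $y_l\ge R_i^{t^*}(l\omega-0)$ for $|l-n|\le j+1-i$. This is clear if $i=0$ or $m_l'>m_l$. If $m'_l=m_l$, the inductive step follows from $g(y_l)\ge y_{l+1}+by_{l-1}-t^*$. Thus $y\ge r$ at the sites $n$ and $n\pm1$. If $m_n'>m_n$, then $y_n-r_n\ge\gamma$. Otherwise $g(y_n)-g(r_n)\ge t^*-\bar t$. So we can take $c=\min(\gamma,(t^*-\bar t)/M)$.
\end{proof}

In particular $z\ge r+c$. For $t\in[t_0,t^*]$ the sequence $r$ is a $t$-supersolution and $z$ is a $t$-subsolution. By Fact \ref{comp} there is a $t$-solution between them, so $[t_0,t^*]\subset T(\omega)$. Together with Lemma \ref{tau}, this proves the first claim of Theorem \ref{main}.

\subsection{The Central Part of the Proof}
We now bound $\tau$ near $\omega$. The following lemma turns a finite subsolution which moves fast enough into such a bound.

\begin{lemma}\label{entry}
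There is $C>0$ with the following property. Let $I\ni\omega$ be a Farey interval with $q\ge2j+4$, and put $k=\lfloor q/2\rfloor$. Let $\omega_2\in I$ be irrational with $\tau(\omega_2)\le\bar t$. Let $P$ and $Q\geq1$ be integers with $P/Q>\omega_2$. Suppose that $x$ is a $t$-subsolution at all $-k<n<Q$, and that
$$x_Q\ge x_0+P,\qquad x_n\in\Lambda_{m_n}\ \text{ and }\ x_n\ge r_n+c\quad\text{for }-k\le n\le0 .$$
Then $\tau(\omega_2)\le t+Cb^{q/4}$.
\end{lemma}
\begin{proof}
We may assume that $t_2=\tau(\omega_2)>t$. Let $u_2,f_2,\Phi_2,h_2^+$ refer to the barrier for $\omega_2$, and put $y_n=h_2^+(n\omega_2)$. By \eqref{itin} and \eqref{laps}, $y_n\in\Lambda_{m_n}$ for $0<|n|<q$, while $y_0\in\Lambda_{0}$ and $m_0=-1$. So $y_0\ge x_0+\gamma$, and $y_n\ge r_n+c$ for $-k\le n\le0$ by Proposition \ref{ref}.

We first bound $d=u_2(x_0)-x_{-1}$ from above. Suppose that $d>0$. By \eqref{inv} and Fact \ref{bar}, we then have $x_{n-1}<u_2(x_n)$ for all $-k<n\le0$. Since $u_2(y_n)\le y_{n-1}$, backward induction gives $x\le y$ on $[-k,0]$. Also $d\le y_{-1}-x_{-1}\le1$.

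Let $Z(\mu)$ be the interpolation of $x$ and $y$ over $r$. By Lemma \ref{interp} it is a $t_2$-subsolution at $-k<n<0$. By \eqref{der},
$$\partial_\mu Z_{-1}\le 1/c,\qquad \partial_\mu Z_0\ge c\gamma/2 .$$
Lemma \ref{area} with $\mu=cd/2$ gives $c^2\gamma d^2/8\le b^{k-1}$. So in all cases $d\le Cb^{q/4}$.

If $t_2>t+Cb^{q/4}$, then
$$x_1\le g(x_0)+t-bx_{-1}=\Phi_2(x_0)+bd-(t_2-t)\le f_2(x_0).$$
By Fact \ref{bar}, $f_2^Q(x_0)\ge x_Q\ge x_0+P$. This contradicts $\rot f_2<P/Q$.
\end{proof}

\begin{proposition}\label{order}
There is $C'>0$ such that, if $I\ni\omega$ is a Farey interval of large enough order and $\omega_2\in I$ is irrational with $\tau(\omega_2)\le\bar t$, then
$$\tau(\omega_2)\le\tau(\omega)+C'\ell(I)^{-2}.$$
\end{proposition}
\begin{proof}
Put $L=\ell(I)$, $\sigma=p^+-q^+\omega>0$ and $\tilde z_n=h(n\omega+\sigma)$. We claim that the arcs $[n\omega,n\omega+\sigma)$, $0\le n<q^-$, are disjoint modulo $1$. Indeed, an integer vector $(n,i)$ with $0<n<q^-$ equals $A(q^-,p^-)+B(q^+,p^+)$ for integers $A,B$ with $B\ne0$ and $AB\le0$. Therefore
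$$|n\omega-i|=|A|(q^-\omega-p^-)+|B|\sigma\ge\sigma .$$
It follows that $z_n$ and $\tilde z_n$ lie in the same lap for $1\le n<L$, and that the numbers $\xi_n=\tilde z_n-z_n$ satisfy $\sum_{n=1}^{L-1}\xi_n\le1$.

At least half of the indices $n\in[2,L-1]$ satisfy $\xi_n\le2/(L-2)$. Choose a non-decreasing sequence $\lambda_n$, equal to $0$ for $n\le1$ and to $1$ for $n\ge L-1$, such that $\lambda_n-\lambda_{n-1}$ is at most $2/(L-2)$ at these indices and vanishes at all others. Let $Z(\lambda)$ be the interpolation of $z$ and $\tilde z$ over $r$, and put $x_n=Z_n(\lambda_n)$. For $1\le n<L$, Lemma \ref{interp} and \eqref{der} give
\begin{align*}
x_{n+1}+bx_{n-1}&\le Z_{n+1}(\lambda_n)+bZ_{n-1}(\lambda_n)+(\lambda_{n+1}-\lambda_n)\xi_{n+1}/c\\
&\le g(x_n)+t_0+\frac{4}{c(L-2)^2}.
\end{align*}
At all other sites $x$ is a $t_0$-solution. Moreover $x_n=z_n$ for $n\le0$, and $x_{q^+}=h(p^+)=x_0+p^+$. We conclude by Lemma \ref{entry} with $P/Q=p^+/q^+$, since $q\geq L$.
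\end{proof}

The next proposition is the recursive inequality. Passing from $I_L$ to $I_R$ makes the orbit of $h(0)$ cross the flat interval at time $q$. By convexity, a small fraction of the corresponding change of parameter is already enough to reach the rotation number $p/q$.

\begin{proposition}\label{contr}
Let $\eta>0$, and let $I$ be a Farey interval of large enough order, depending on $\omega$ and $\eta$, with $\omega\in I_L$. Let $\omega_2\in I_L$ and $\omega_1\in I_R$ be irrational with $\tau(\omega_1),\tau(\omega_2)\le\bar t$. Then
$$\tau(\omega_2)\le\tau(\omega)+\eta\,|\tau(\omega_1)-\tau(\omega)|+b^{q/5}.$$
\end{proposition}
\begin{proof}
Let $t_1=\tau(\omega_1)$ and $z'_n=h_1(n\omega_1)$, where $h_1$ refers to the barrier for $\omega_1$. By \eqref{itin}, $z_n$ and $z'_n$ lie in the same lap for $|n|<q$. For $n\ge q$ the lap of $z'_n$ is not to the left of that of $z_n$. Put $k=\lfloor q/2\rfloor$. By Proposition \ref{ref}, the sequences $X=z-r$ and $X'=z'-r$ are at least $c$ on $[-k,q]$.

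We have $0<p-q\omega<1/q^-$ and $0<q\omega_1-p<1/q^+$. So $z'_q\in\Lambda_p$ and $z'_0\in\Lambda_{-1}$, and $r_q=r_0+p$ when $\ell(I)$ is large. Therefore
$$X'_0+\gamma\le X_q'\le2,\qquad X_q=X_0-\varepsilon,\qquad\text{where }\varepsilon=h(0)-h(q\omega-p).$$
By the left-continuity of $h$, we have $\varepsilon\to0$ as $\ell(I)\to\infty$.

Put $\lambda=4\varepsilon/(\gamma c^2)$, which we may assume to be less than $1$. Let $x$ be the interpolation of $z$ and $z'$ over $r$ with this $\lambda$. Then
$$\frac1{x_q-r_q}-\frac1{x_0-r_0}=(1-\lambda)\Big(\frac1{X_q}-\frac1{X_0}\Big)+\lambda\Big(\frac1{X'_q}-\frac1{X'_0}\Big)\le\frac{\varepsilon}{c^2}-\frac{\lambda\gamma}{4}=0 .$$
Thus $x_q\ge x_0+p$. By Lemma \ref{interp}, $x$ is a $t_\lambda$-subsolution at all $-k<n<q$, where
$$t_\lambda-t_0=\lambda(t_1-t_0)\frac{t^*-t_\lambda}{t^*-t_1}\le2\lambda|t_1-t_0| .$$
Lemma \ref{entry} with $P/Q=p/q$ gives $\tau(\omega_2)\le t_0+2\lambda|t_1-t_0|+Cb^{q/4}$. When $\ell(I)$ is large, $2\lambda\le\eta$ and $Cb^{q/4}\le b^{q/5}$.
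\end{proof}

\paragraph{Analysis of the Recurrence.} We now let $\omega$ vary. Fix $s>1/2$ and choose $\kappa\in(0,1)$ with $2s(1-\kappa)>1$. Then choose $\eta\in(0,1)$ such that
\begin{equation}\label{eta}
\eta^{s\kappa}\,\Xi<1,\qquad\text{where }\Xi=\sum_{a\ge1}a^{-2s(1-\kappa)} .
\end{equation}
For each integer $N$ with $b^{N/5}\le\eta$, let $\Omega_N$ be the set of irrational $\omega$ for which $\bar t-\tau(\omega)\ge1/N$, $C'\le N$, and Propositions \ref{order} and \ref{contr} hold for all orders $\ell(I)\ge N$. Every irrational number belongs to some $\Omega_N$. So the irrational numbers are covered by countably many sets
$$\Omega'=\Omega_N\cap I_0\cap\tau^{-1}(J),$$
where $I_0$ is a Farey interval of order at least $N$ and $J$ is an interval of length $1/N$. It is enough to prove that each $\tau(\Omega')$ has zero $s$-dimensional Hausdorff measure.

For a Farey interval $I\subset I_0$ let $d(I)$ be the diameter of $\tau(\Omega'\cap I)$. Say that $I$ \emph{splits} if both $I_L$ and $I_R$ meet $\Omega'$. The two propositions give
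\begin{equation}\label{two}
d(I)\le N\ell(I)^{-2},\qquad\qquad d(I_L)\le\eta\,d(I)+b^{q/5}\quad\text{if $I$ splits}.
\end{equation}

A point of $\Omega'$ determines a path of nested Farey intervals starting at $I_0$. A step from an interval which splits is called a \emph{left choice} or a \emph{right choice}. All other steps are determined by $\Omega'$. Only countably many paths contain finitely many left choices, and we discard them.

For any other path, let $a_i-1$ be the number of right choices between the $(i-1)$-th and the $i$-th left choice. The interval reached by the $k$-th left choice depends only on $a_1,\dots,a_k$, and we denote it by $I(a_1,\dots,a_k)$. We bound its value of $d$ in two ways.
\begin{itemize}
\item A right step replaces $q^-$ by $q^-+q^+$, and a left step replaces $q^+$ by $q^-+q^+$. If we start from an interval of order $\ell$ and make at least $a-1$ right steps, then $q^-\ge a\ell$. After a left step the order equals $q^-$. So $I(a_1,\dots,a_k)$ has order at least $Na_1\cdots a_k$, and \eqref{two} gives
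$$d(I(a_1,\dots,a_k))\le(a_1\cdots a_k)^{-2}.$$
\item Each step increases $q$ by at least $N$. So $b^{q/5}\le\eta^k$ at the $k$-th left choice. Since $d(I_0)\le1$, induction using \eqref{two} gives
$$d(I(a_1,\dots,a_k))\le(k+1)\eta^k .$$
\end{itemize}
Raise the first bound to the power $s(1-\kappa)$, the second to the power $s\kappa$, and multiply. We obtain
$$\sum_{a_1,\dots,a_k}d(I(a_1,\dots,a_k))^s\le(k+1)^{s\kappa}\big(\eta^{s\kappa}\,\Xi\big)^k,$$
which tends to $0$ by \eqref{eta}. This completes the proof of Theorem \ref{main}.\qed

\section{Proof of Theorem \ref{birk}}\label{secB}
\subsection{Basic Definitions and Facts about Birkhoff Attractors}
We follow \cite{LC}. For $R>(|t|+\max|\varphi|)/(1-b)$, the map $F_t$ sends the annulus $\{|y|\le R\}$ into its interior. The \emph{global attractor} is
$$\mathcal A=\bigcap_{n\ge0}F_t^n\{|y|\le R\}.$$
It has zero area and does not depend on $R$. Its complement is the union of the two open sets $U^\pm=\bigcup_{n\geq0}F_t^n\{\pm y>R\}$. The \emph{Birkhoff attractor} is $\mathcal B=\overline{U^+}\cap\overline{U^-}$.

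The \emph{upper rotation number} $\rho^+(t)$ is the limit of $(x_0-x_{-n})/n$ along the backward orbit of the highest point of $\mathcal B$ on any vertical line. The number $\rho_{\max}(t)$ is the largest rotation number of an orbit in $\mathcal A$. The numbers $\rho^-$ and $\rho_{\min}$ are defined symmetrically.

\begin{lemma}\label{att}
Both $\rho^+(t)$ and $\rho_{\max}(t)$ are rotation numbers of barriers for $t$. They do not decrease when $\varphi+t$ is replaced by a pointwise larger $1$-periodic $C^1$ function.
\end{lemma}
\begin{proof}
The highest points of a closed set $X$ are described by its \emph{profile} $x\mapsto\min\{a:(a,x)\in X\}$. Suppose that $X$ has profile $u\in\U$. Then $F_t(X)$ has profile $P_tu$. Indeed, a point $(x,x')\in F_t(X)$ satisfies $x'\le\Phi(x)$, and the point $(P_tu(x'),x')$ is the image of a point of the graph of $u$. In particular, if an invariant closed set has its profile in $\U$, then this profile is a barrier.

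The sets $F_t^n\{y\le-R\}$ increase, and their profiles are $P_t^n(x\mapsto x+R)$. The closure of their union is the invariant set $\overline{U^-}$. Its profile $u$ is the left-continuous modification of the limit of these profiles, so $u$ is a barrier. Since $U^+\cup U^-$ is dense, the highest point of $\overline{U^-}$ on a vertical line also lies in $\overline{U^+}$. So $u$ is the profile of $\mathcal B$. The backward orbits of the highest points of $\mathcal B$ are the sequences $u^n(x_0)$, and therefore $\rho^+(t)=\rot f$.

The sets $F_t^n\{y\le R\}$ decrease to the invariant set $\mathcal A\cup U^-$. Its profile is $u=\sup_nP_t^n(x\mapsto x-R)\in\U$. So $u$ is a barrier, and its graph lies in $\mathcal A$ because $U^-$ is open. All orbits in $\mathcal A$ satisfy $x_{n+1}\le f(x_n)$. Equality holds for the orbits which are limits of the backward sequences $u^n(x_0)$. Hence $\rho_{\max}(t)=\rot f$.

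These constructions only require $\varphi$ to be $C^1$. Increasing $\varphi+t$ decreases $P_t$, so it decreases both barriers and increases the corresponding maps $f$.
\end{proof}

\subsection{End of the Proof}
If $\rho^+(t)$ or $\rho_{\max}(t)$ is an irrational number $\omega$, then $t=\min T(\omega)\in E$ by Lemmas \ref{tau} and \ref{att}. This proves the first claim of Theorem \ref{birk}.

The four functions of $t$ are monotone, so their rational level sets are intervals, with countably many endpoints in all. If $t$ is neither in $E$ nor one of these endpoints, the four functions are constant on some interval $[t-\delta,t+\delta]$. By Lemma \ref{att} they keep their values for any function lying between $\varphi+t-\delta$ and $\varphi+t+\delta$. This proves the second claim.

If $\rho^+(t)=\rho^-(t)=\omega$ is irrational, then $t=\min T(\omega)=\max T(\omega)$, contrary to Theorem \ref{main}. This proves the third claim.\qed

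\paragraph{Proof of Corollary \ref{std}.} Put $A=1+b$. Then $g'=A+v$ with $v=K\cos2\pi x$, and $M=A+K$. Where $g'>0$, the inequality $Sg\le0$ reads $v^2-2Av-3K^2\le0$. This is equivalent to
$$g'\ge s_0:=2A-\sqrt{A^2+3K^2}.$$
Condition \eqref{range} says that $s_0<b/M$. It holds for $K\ge A$, since then $s_0\le0$. Choose $s$ with $\max(0,s_0)<s<b/M$. We have $A-K\le\max(0,s_0)$, so $\min g'<s<\max g'$. The hypotheses hold with $\Lambda$ a component of $\{g'\ge s\}$.\qed

\section{Appendix}
We prove Proposition \ref{nowand}. Throughout, the parameter is $t_0$. Suppose that a sequence $x$ as in the statement exists.

\paragraph{Two extreme solutions.} We apply Fact \ref{comp} on $\{n\ge1\}$. Let $v$ be the least solution between $z$ and $x$ with $v_0=\bb$. Let $w$ be the greatest solution between the supersolution $(f^n(\bb))_{n\geq0}$ and $z^+$ with $w_0=\alpha$. For $n\ge1$ both $v_n$ and $w_n$ lie in $V_n$, and by Fact \ref{bar},
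\begin{equation}\label{slack}
v_1\le x_1\le\Phi(\alpha)<\Phi(\bb)\le f(\bb)\le w_1 .
\end{equation}

\paragraph{Tails.} Consider sequences $(y_0,\dots,y_n)$, $n\geq1$, with $y_i\in V_i$ for all $i$. Call such a sequence
\begin{itemize}
\item an \emph{upper tail} if $y_0=\bb$, $y_1\le\Phi(\bb)$, and it is a subsolution at $1,\dots,n-1$;
\item a \emph{lower tail} if $y_0=\alpha$, $y_1\ge\Phi(\alpha)$, and it is a supersolution at $1,\dots,n-1$.
\end{itemize}
Extend a tail to the past by $y_{-i}=u^i(y_0)\in V_{-i}$. It is then a subsolution, respectively a supersolution, at all sites before $n$.

Let $W_n^+$ be the maximum of $y_n-z_n$ over upper tails, and $W_n^-$ the maximum of $z_n^+-y_n$ over lower tails. Put $W_n=\min(W_n^+,W_n^-)$.

By \eqref{slack}, $w$ gives lower tails, and $x$ gives upper tails once $x_0$ is lowered to $\bb$. Since $x_0>z_0$ and $w_0<z_0^+$, Fact \ref{comp} gives $x_n>z_n$ and $w_n<z_n^+$ for all $n\geq1$. So $0<W_n\le|V_n|\to0$. Hence there are arbitrarily large $N$ such that
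\begin{equation}\label{record}
W_N\le W_n\qquad\text{for }1\le n\le N .
\end{equation}
We shall show that $W_N\ge2W_N$ for large $N$ of this kind, which is absurd.

\paragraph{Space on both sides.} Among the indices $1\le n<N$, let $i^+$ and $i^-$ be those for which the fractional part of $n\omega$ is largest and smallest. Put
$$\sigma^+=\lceil i^+\omega\rceil-i^+\omega,\qquad \sigma^-=i^-\omega-\lfloor i^-\omega\rfloor .$$
Take an upper tail $y^+$ realizing $W^+_{N-i^+}$ and a lower tail $y^-$ realizing $W^-_{N-i^-}$. For $0\le n\le N$ define
$$D_n=y^+_{n-i^+}+\lceil i^+\omega\rceil,\qquad A_n=y^-_{n-i^-}+\lfloor i^-\omega\rfloor .$$
Then $D$ is a subsolution and $A$ is a supersolution at $1,\dots,N-1$. Moreover $\Theta(D_n)=n\omega+\sigma^+$ and $\Theta(A_n)=n\omega-\sigma^-$. This has three consequences.
\begin{itemize}
\item We have $A_n<z_n$ and $z_n^+<D_n$. For fixed $n$, $A_n\to z_n$ and $D_n\to z_n^+$ as $N\to\infty$.
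\item For $1\le n<N$, the points $A_n$ and $D_n$ lie in the lap containing $V_n$. This uses the choice of $i^\pm$, and the fact that $D_{i^+}$ and $A_{i^-}$ are endpoints of the relevant laps.
\item By \eqref{record},
\begin{equation}\label{space}
D_N\ge z_N^++W_N,\qquad A_N\le z_N-W_N .
\end{equation}
\end{itemize}

Fact \ref{comp} gives a solution $\tilde A$ on $[1,N-1]$ between $A$ and $v$, with $\tilde A_0=\bb$ and $\tilde A_N=A_N$. It also gives a solution $\tilde D$ between $w$ and $D$, with $\tilde D_0=\alpha$ and $\tilde D_N=D_N$. Any limit of $\tilde A$ as $N\to\infty$ is a solution between $z$ and $v$ which starts at $\bb$, so it equals $v$. Thus $\tilde A_1\to v_1$. In the same way, $\tilde D_1\to w_1$.

\paragraph{The upper tails grow.} Lower $D_0$ to $\bb$, which keeps $D$ a subsolution. Let $Z$ be the interpolation of $v$ and $D$ over $\tilde A$ with $\lambda=8/9$. By Lemma \ref{interp}, $Z$ is a subsolution. It satisfies $Z_0=\bb$ and $Z\ge v$. For large $N$, \eqref{slack} gives
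$$Z_1\le\tilde A_1+9(v_1-\tilde A_1)\le\Phi(\bb).$$
By Fact \ref{bar}, $Z_n\le f^n(\bb)\le z_n^+$. So $Z$ is an upper tail.

Put $L_1=v_N-A_N$, $\zeta=Z_N-v_N$ and $L_2=D_N-Z_N$. The definition of $Z_N$ is the cross-ratio identity
\begin{equation}\label{cr}
\frac{L_1L_2}{(L_1+\zeta)(L_2+\zeta)}=\frac19 .
\end{equation}
By \eqref{space} we have $L_1,L_2\ge W_N$, so $\zeta\ge2W_N$. Therefore $|V_N|\ge W_N^+\ge2W_N$.

\paragraph{The lower tails grow.} Raise $A_0$ to $\alpha$, which keeps $A$ a supersolution, and put
$$Z'_n=\tilde D_n-\langle\tilde D_n-w_n,\,\tilde D_n-A_n\rangle_{8/9}.$$
By the mirror version of Lemma \ref{interp}, $Z'$ is a supersolution. It satisfies $Z_0'=\alpha$ and $Z'\le w$. For large $N$, \eqref{slack} gives
$$Z_1'\ge\tilde D_1-9(\tilde D_1-w_1)\ge\Phi(\alpha).$$
By Fact \ref{comp}, $\max(Z',z)$ is a lower tail.

If $Z'_N\le z_N$, then $W_N^-=|V_N|\ge2W_N$. Otherwise $D_N-w_N$ and $Z_N'-A_N$ are both at least $W_N$, by \eqref{space}. The identity \eqref{cr} holds for these two lengths and $\zeta=w_N-Z_N'$, so again $W_N^-\ge\zeta\ge2W_N$.

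Thus $W_N\ge2W_N>0$. This contradiction proves Proposition \ref{nowand}.\qed

\end{document}
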